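\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textheight=630pt,textwidth=468pt,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ba}{\mathbf a}\newcommand{\be}{\mathbf e}\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}\newcommand{\bn}{\mathbf n}\newcommand{\br}{\mathbf r}
\newcommand{\bt}{\mathbf t}\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}\newcommand{\bnu}{\boldsymbol\nu}\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\brho}{\boldsymbol\rho}
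\newcommand{\bM}{\mathbf M}\newcommand{\bD}{\mathbf D}\newcommand{\bZ}{\mathbf Z}
\newcommand{\bO}{\mathbf\Omega}\newcommand{\Id}{\mathbf{Id}}
\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}

\title{Cosparse recovery from Gaussian measurements:\\ a square-root law for the frame bound ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a signal has $s$ nonzero coefficients with respect to a frame with $p$ elements and frame bounds $A$, $B$. Analysis $\ell_1$-minimization recovers it from order $(B/A)\,s\ln(ep/s)$ Gaussian measurements, and for this method the factor $B/A$ is unavoidable. We give an efficient decoder that needs only order $\sqrt{B/A}\,s\ln(ep/s)$ measurements, for every frame. The guarantee is uniform, stable and robust. In particular, sparse linear regression with a known Gaussian covariance can be solved with a number of samples proportional to the square root of the condition number. Two conditional lower bounds complement this result. Under a known hypothesis on sparse principal component analysis, no polynomial-time decoder that tolerates noise improves the exponent $1/2$ in the range $B/A\le s^2$. Under the learning with errors assumption, the logarithm cannot be replaced by a constant, even for an orthonormal basis and polynomially small noise.
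\end{abstract}

\medskip
{\bf Keywords:} compressive sensing, analysis sparsity, frames, Gaussian random matrices, condition number, computational lower bounds.

\section{Introduction}

In the analysis model of compressive sensing, a signal is simple if most of its inner products with a given family of vectors vanish \cite{CENR,NDEG}. When the family is an orthonormal basis or a tight frame, convex optimization reconstructs such a signal from a number of random measurements that exceeds the sparsity only by a logarithmic factor. For general frames the known guarantees deteriorate linearly in the ratio of the frame bounds.

This loss is not statistical, since an exhaustive search over all supports is insensitive to the frame bounds. The question is how much of it an efficient algorithm has to pay. The same question arises in sparse regression with correlated covariates, where linear dependence on the condition number is a familiar barrier.

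We show that the square root of the ratio suffices. We also give evidence, in the form of a reduction, that the square root is necessary.

\subsection{Problem statement and main results}

Let $\bO\in\RR^{p\times d}$ be a frame with bounds $0<A\le B$, that is,
\[
A\norm{\bx}_2^2\le\norm{\bO\bx}_2^2\le B\norm{\bx}_2^2\qquad\text{for all }\bx\in\RR^d .
\]
Let $\bM\in\RR^{m\times d}$ be a Gaussian random matrix, by which we mean that its entries are independent and standard normal. We are given $\bO$, $\bM$ and $\by=\bM\bx$, possibly with noise, and we know that $\bO\bx$ has at most $s$ nonzero entries, $1\le s\le p$. Kabanava and Rauhut \cite{KR} proved that
\begin{equation}\label{eq:l1}
\min_{\bz\in\RR^d}\norm{\bO\bz}_1\quad\text{subject to}\quad\bM\bz=\by
\end{equation}
recovers all such $\bx$ with high probability if $m$ is at least a constant multiple of $(B/A)\,s\ln(ep/s)$.

For \eqref{eq:l1} the factor $B/A$ is really needed. Let $\bx$ be the indicator vector of a set $S$ of size $s$, and let $\bO$ be diagonal with entries $\sqrt\kappa$ on $S$ and $1$ elsewhere, so that $B/A=\kappa$. The least-norm solution $\bz$ that uses $2m$ fixed columns outside $S$ has $\norm{\bO\bz}_1=O(\sqrt{ms})$ with high probability, while $\norm{\bO\bx}_1=\sqrt\kappa\,s$. So \eqref{eq:l1} fails if $d\ge s+2m$ and $m$ is below a small multiple of $\kappa s$. This particular frame can be repaired by rescaling its rows. Our first result applies to all frames.

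\begin{theorem}\label{th:exact}
There are an absolute constant $C$ and a decoder with the following property. Let $0<\eps<1$ and
\begin{equation}\label{eq:m}
m\ge C\sqrt{\frac BA}\,\Big(s\ln\frac{ep}{s}+\ln\frac1\eps\Big).
\end{equation}
Then with probability at least $1-\eps$ the decoder recovers every $\bx\in\RR^d$ with $\norm{\bO\bx}_0\le s$ exactly from $\by=\bM\bx$. Apart from linear algebra, it solves $O(\ln(2QB/A))$ second-order cone programs, where $Q$ is the ratio of $\norm{\bO\bx}_2$ to the smallest nonzero modulus of an entry of $\bO\bx$.
\end{theorem}

The next theorem covers approximately cosparse signals and two kinds of noise. The vector $\bn$ is fixed before $\bM$ is drawn, which includes any random noise independent of $\bM$. The vector $\bn'$ may depend on $\bM$ and $\bx$. We write $\sigma_s(\bw)_1$ for the $\ell_1$-distance from $\bw$ to the $s$-sparse vectors.

\begin{theorem}\label{th:robust}
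There are an absolute constant $C$ and a decoder with the following property. Assume \eqref{eq:m} and fix $\bn\in\RR^m$. With probability at least $1-\eps$, for all $\bx\in\RR^d$, all $\bn'\in\RR^m$ and all $\eta>0$ with
\begin{equation}\label{eq:eta}
\eta\ge\frac{\norm{\bn}_2}{\sqrt m}+\sqrt{\frac BA}\left(\frac{\norm{\bn'}_2}{\sqrt m}+\frac{\sigma_s(\bO\bx)_1}{\sqrt{As}}\right),
\end{equation}
the decoder, given $\eta$ and $\by=\bM\bx+\bn+\bn'$, returns $\hat\bx$ with $\norm{\bx-\hat\bx}_2\le C\eta$. The number of cone programs that it solves is $O\big(\ln(B/A)+\ln(2+\norm{\by}_2/(\eta\sqrt m))\big)$.
\end{theorem}

Thus independent noise is amplified only by an absolute constant. For adversarial noise and for the approximation error we lose a factor $\sqrt{B/A}$ compared with the error bounds in \cite{KR}.

These theorems contain a statement about regression. Let $\mathbf X$ have independent $N(0,\mathbf\Sigma)$ rows with $\mathbf\Sigma$ known and positive definite, and let $\boldsymbol\theta\in\RR^d$ be $s$-sparse. Put $\bO=\mathbf\Sigma^{-1/2}$, $\bM=\mathbf X\bO$ and $\bx=\mathbf\Sigma^{1/2}\boldsymbol\theta$. Then $\mathbf X\boldsymbol\theta=\bM\bx$, and $B/A$ is the condition number of $\mathbf\Sigma$. Hence order $\sqrt{\operatorname{cond}(\mathbf\Sigma)}\,s\ln(ed/s)$ samples suffice to find $\boldsymbol\theta$ efficiently, or to reach a prediction error of the order of the noise variance.

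The square root comes from alternating between the signal and its coefficients. Put $\delta^2=s\ln(ep/s)/m$. An $\ell_1$-constrained fit turns a sparse coefficient error of size $R$ into a signal error of size $\delta R/\sqrt A$. Backprojection with independent measurements, followed by thresholding, turns a signal error of size $\rho$ into a sparse coefficient error of size $\delta\sqrt B\rho$. A round trip therefore multiplies the error by $\delta^2\sqrt{B/A}$. The main work is to show that two fixed blocks of measurements serve for all rounds and all signals.

\medskip

We turn to lower bounds. The first one rests on the polynomial-time form of an assumption of Buhai, Ding and Tiegel \cite{BDT}, who support it by low-degree and statistical query lower bounds.

\begin{hypothesis}[Sparse PCA with a negative spike]\label{hy:pca}
Let $\bu\in\{0,\pm1\}^N$ be uniformly distributed among the vectors with $k$ nonzero entries, and put $\bv=(-1,\bu)/\sqrt{k+1}$. Let $\theta=\theta(k)\in(0,1)$, and fix $0<\gamma\le0.1$. No randomized polynomial-time algorithm decides with success probability $1-o(1)$ whether $o(\min\{N,k^{2-\gamma}\})$ independent samples come from $N(0,\Id)$ or from $N(0,\Id-\theta\bv\bv^T)$.
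\end{hypothesis}

\begin{theorem}\label{th:lower}
Assume Hypothesis~\ref{hy:pca}. Fix $0<\beta\le2$, $0<\epsilon\le1/5$ and $\sigma>0$. No randomized polynomial-time decoder has the following property for all large $s$.

For every frame with $p\le s^3$ and $B/A\le s^\beta$, and every $\bx$ with $\norm{\bO\bx}_0\le s$ and $\norm{\bx}_2\le2$, given $\bO$, a Gaussian matrix $\bM$ with
\[
m=\big\lfloor (s^\beta)^{1/2-\epsilon}\,s\big\rfloor
\]
rows, and $\by=\bM\bx+\sigma\bg$ with $\bg\sim N(0,\Id)$, it returns $\hat\bx$ with $\norm{\bx-\hat\bx}_2\le1/2$ with probability at least $2/3$.
\end{theorem}

If $\sigma$ is a small constant, Theorem~\ref{th:robust} solves this very task with $m=O((s^\beta)^{1/2}s\ln s)$. So the exponent $1/2$ is optimal.

At a constant noise level the logarithm in \eqref{eq:m} is needed for statistical reasons. At a polynomially small noise level it is not, but it remains a computational obstacle. For this we use a standard cryptographic assumption. By Regev's reduction \cite{Regev}, it holds unless quantum algorithms can approximate worst-case lattice problems within polynomial factors in polynomial time.

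\begin{hypothesis}[Learning with errors]\label{hy:lwe}
For every $b>0$ there is a polynomially bounded modulus $q=q(n)$ with the following property. Let $N$ be polynomial in $n$, let $\mathbf C\in\ZZ_q^{n\times N}$ and $\mathbf f\in\ZZ_q^n$ be uniform, and let $\be\sim N(0,n^{-2b}\Id)$. No randomized polynomial-time algorithm that is given $\mathbf C$ distinguishes $\mathbf C^T\mathbf f/q+\be\bmod1$ from a uniform element of $[0,1)^N$ with inverse-polynomial advantage.
\end{hypothesis}

\begin{theorem}\label{th:lwe}
Assume Hypothesis~\ref{hy:lwe}. Fix $0<\alpha<1$, $c>0$ and $0<\lambda<2(1-\alpha)/\alpha$. Let $s=\lfloor d^\alpha\rfloor$ and $m=\lfloor\lambda s\rfloor$, and let $\bx\in\{0,1\}^d$ be uniform among the vectors with $s$ ones. No randomized polynomial-time decoder recovers $\bx$ from a Gaussian matrix $\bM$ and $\by=\bM\bx+d^{-c}\bg$ with probability at least $1/2$ for all large $d$.
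\end{theorem}

For $c\ge2$, a union bound shows that exhaustive search succeeds here with $m=s$. Letting $\alpha\to0$, we see that no fixed multiple of $s$ is enough for an efficient decoder.

The lower bounds have limits. Both are conditional and both use some noise. Theorem~\ref{th:lwe} gives order $s\ln(d/s)/\ln s$ rather than $s\ln(d/s)$. We do not know whether the square root remains optimal when $B/A$ is much larger than $s^2$.

\subsection{Related work}

Guarantees for \eqref{eq:l1} were obtained for tight frames in \cite{CENR} and for general frames in \cite{Foucart,KR}. The signal-dependent estimates in \cite{KRZ,GKM} are often much sharper. They concern the same program, so they cannot avoid the example above. The greedy methods of \cite{GNEGD} assume access to near-optimal projections onto the cosparse vectors, which are not available for a general frame.

For the lasso with correlated Gaussian designs, the standard bound is linear in the condition number \cite{RWY}. Better bounds are known if the covariance has additional structure, such as few outlying eigenvalues or a dependency graph of small treewidth \cite{KKMR21,KKMR23,KKMR24}, or if the support is random \cite{CMS}. Theorem~\ref{th:exact} needs neither. To our knowledge it is the first sublinear dependence on the condition number for an efficient method that covers all frames and all supports.

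Several hardness results point to a linear barrier. Those in \cite{ZWJ,LMW} concern worst-case designs and sparse outputs. For Gaussian designs with \emph{unknown} covariance, \cite{BDT,KKMR24} give evidence that nearly $s^2$ samples are needed, and the hard covariances in \cite{BDT} have condition number of order $s$. Our decoder uses both the randomness of the design and the knowledge of the frame. Theorem~\ref{th:lower} adapts the reduction of \cite{BDT,KKMR24} to a known frame.

The ingredients of the decoder are familiar. Its correction step is that of the debiased lasso \cite{ZZ,JM}. Sample splitting, debiasing and thresholding were combined for isotropic designs in \cite{NT}, and the outer loop resembles iterative hard thresholding \cite{BD}. What is new here is that the combination shares the condition number between two estimation steps, together with the uniform analysis.

For isotropic designs, low-degree evidence for the logarithmic factor is given in \cite{FP}, while lattice reduction removes it for discrete signals and exponentially small noise \cite{GZ}. Lattice-based hardness was shown in \cite{GVV24} in the regime with many solutions. Theorem~\ref{th:lwe} covers a regime in which the signal is uniquely determined. Its proof combines the lossy matrices of \cite{GKPV} with the passage from uniform to Gaussian variables used in \cite{GVV22}.

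\subsection{Notation}

We write $\norm{\bw}_0$ for the number of nonzero entries of $\bw$, and $H_k(\bw)$ for a vector that keeps $k$ entries of largest modulus and sets the others to zero. The subspace of vectors supported on $S$ is $\RR^S$. For a bounded set $T$, the radius is $\sup_{\bv\in T}\norm{\bv}_2$ and the Gaussian width is $\ell(T)=\EE\sup_{\bv\in T}\ip{\bg,\bv}$, where $\bg\sim N(0,\Id)$. The operator and Frobenius norms are $\norm{\cdot}_{2\to2}$ and $\norm{\cdot}_F$. The symbol $\lesssim$ hides an absolute constant.

\section{Uniform recovery}\label{sec:upper}

In this section we prove Theorems~\ref{th:exact} and~\ref{th:robust}. Write $\kappa=B/A$. After multiplying $\bO$ by a scalar we may assume $A=1$.

If $4\sqrt\kappa\,s>p$, then \eqref{eq:m} gives $m\ge C(d/4+\ln(1/\eps))$. For large $C$, the smallest singular value of $\bM$ is then at least $\sqrt m/2$ with probability $1-\eps$, and least squares proves both theorems. From now on we assume $4\sqrt\kappa\,s\le p$.

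\subsection{The decoder}

Let $\bD=(\bO^T\bO)^{-1}\bO^T$. Then $\bD\bO=\Id$, the matrix $\bO\bD$ is an orthogonal projection, and
\[
\norm{\bD}_{2\to2}\le1,\qquad\norm{\bO}_{2\to2}\le\sqrt\kappa .
\]
Put $m_0=\lfloor m/2\rfloor$. Let $\bM_1$ and $\bM_2$ consist of the first and the next $m_0$ rows of $\bM$, divided by $\sqrt{m_0}$. Define $\by_1$ and $\by_2$ from $\by$ in the same way. We set
\[
\delta=c\,\kappa^{-1/4},\qquad L=\delta^2m_0,
\]
where $c\in(0,1/2]$ is a small absolute constant. The constants hidden in $\lesssim$ will not depend on $c$. We have $1/\delta\le p/(cs)$. So if $C$ in \eqref{eq:m} is large enough in terms of $c$, then
\begin{equation}\label{eq:L}
L\ge s\ln\frac{ep}{s\delta}+\ln\frac8\eps .
\end{equation}
Define the symmetric convex set
\[
K=\{\bD\bu:\ \norm{\bu}_1\le2\sqrt s,\ \norm{\bu}_2\le1\}
\]
and, for $\br\in\RR^{m_0}$, the regularized fit
\[
\Pi(\br)=\argmin_{\bz\in K}\ \norm{\bM_1\bz-\br}_2^2+\delta^2\norm{\bz}_2^2 .
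\]
The decoder sets
\[
\zeta=2\eta/c^2,\qquad\bw_0=\mathbf0,\qquad R_j=2^{-j}\delta^{-3}(\norm{\by_1}_2+\zeta),
\]
and performs the following steps for $j=0,1,2,\dots$
\begin{enumerate}
\item Fit: $\bx_j=\bD\bw_j+R_j\,\Pi\big((\by_1-\bM_1\bD\bw_j)/R_j\big)$.
\item If $\delta R_j<2\zeta$, return $\bx_j$.
\item Correct and threshold: $\bw_{j+1}=H_{2s}\big(\bO\,[\bx_j+\bM_2^T(\by_2-\bM_2\bx_j)]\big)$.
\end{enumerate}
For Theorem~\ref{th:exact} we take $\eta=0$, return $\mathbf0$ if $\by_1=\mathbf0$, and replace step 2 by a test. If $\bM_1\bD\bu=\by_1$ has a solution $\bu$ supported on $\supp\bw_j$, we return $\bD\bu$.

\subsection{The error set of the fit}

We use three standard facts. The first follows from the Sudakov--Fernique inequality and the second from Gaussian concentration, see \cite{Vershynin}. The third is the matrix deviation inequality of \cite{LMPV}.

\begin{lemma}\label{lm:tools}
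\begin{enumerate}
\item[(a)] If $f$ is $\Lambda$-Lipschitz on $T$ for the Euclidean norms, then $\ell(f(T))\le\Lambda\,\ell(T)$.
\item[(b)] If $T_1,\dots,T_J$ have radius at most $\rho$, then $\ell(\bigcup_jT_j)\le\max_j\ell(T_j)+\rho\sqrt{2\ln J}$.
\item[(c)] If $T\subset\RR^d$ has radius $\rho$, then for $i=1,2$, with probability at least $1-2e^{-L}$,
\[
\sup_{\bv\in T}\big|\norm{\bM_i\bv}_2-\norm{\bv}_2\big|\lesssim\frac{\ell(T)+\rho\sqrt L}{\sqrt{m_0}} .
\]
\end{enumerate}
\end{lemma}

Call a set \emph{thin} if its radius is $\lesssim1$ and its width is $\lesssim\sqrt L$. For a thin set the right-hand side in (c) is $\lesssim\delta$. Sums, differences and unions of a bounded number of thin sets are thin.

By (b) and \eqref{eq:L}, the following two sets are thin:
\[
\cS=\{\be\in\RR^p:\ \norm{\be}_0\le4s,\ \norm{\be}_2\le1\},\qquad
V=\{\bD\be:\ \norm{\be}_0\le4s,\ \norm{\bD\be}_2\le1\}.
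\]
Indeed, each is a union of $\binom p{4s}$ unit balls of subspaces of dimension at most $4s$.

Splitting a vector $\bu$ into blocks of $4s$ entries of decreasing modulus gives blocks whose norms sum to at most $\norm{\bu}_2+\norm{\bu}_1/\sqrt{4s}$. Hence $\bD\cS\subset K\subset2\conv(\bD\cS)$, and $K$ is thin by (a). The set $U=\kappa^{-1/2}\bO^T\cS$ is thin by (a) as well.

Apply (c) to $2K\cup V$. With probability at least $1-2e^{-L}$,
\begin{equation}\label{eq:E1}
\big|\norm{\bM_1\bv}_2-\norm{\bv}_2\big|\lesssim\delta\qquad\text{for all }\bv\in2K\cup V.
\end{equation}
We fix such an $\bM_1$ for the rest of the section. If $c$ is small, then $\norm{\bM_1\bv}_2\le2$ on $K$, and
\begin{equation}\label{eq:rip}
\tfrac12\norm{\bD\be}_2\le\norm{\bM_1\bD\be}_2\le2\norm{\bD\be}_2\qquad\text{whenever }\norm{\be}_0\le4s .
\end{equation}

\begin{lemma}\label{lm:fit}
The map $\Pi$ is $1/(2\delta)$-Lipschitz. For all $\be\in\cS$ and $\bnu\in\RR^{m_0}$,
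\[
\norm{\bD\be-\Pi(\bM_1\bD\be+\bnu)}_2\lesssim\delta+\norm{\bnu}_2 .
\]
\end{lemma}

\begin{proof}
Let $\bv=\Pi(\br)-\Pi(\br')$. Adding the first-order optimality conditions of the two problems gives
\[
\norm{\bM_1\bv}_2^2+\delta^2\norm{\bv}_2^2\le\ip{\br-\br',\bM_1\bv}\le\tfrac14\norm{\br-\br'}_2^2+\norm{\bM_1\bv}_2^2 ,
\]
which is the Lipschitz bound.

Now let $\br=\bM_1\bD\be+\bnu$. The point $\bD\be$ lies in $K$ and has norm at most $1$, so $\norm{\bM_1\Pi(\br)-\br}_2^2\le\norm{\bnu}_2^2+\delta^2$. Therefore $\bh=\bD\be-\Pi(\br)$ satisfies $\norm{\bM_1\bh}_2\le2\norm{\bnu}_2+\delta$. Since $\bh\in2K$, the claim follows from \eqref{eq:E1}.
\end{proof}

Let $\ba_1$ and $\ba_2$ be the two blocks of $\bn/\norm{\bn}_2$ that correspond to $\bM_1$ and $\bM_2$, and let both be zero if $\bn=\mathbf0$. The normalized errors that the fit can produce lie in
\[
\cH=\big\{\bD\be-\Pi(\bM_1\bD\be+\tau\ba_1+\bnu):\ \be\in\cS,\ 0\le\tau\le\delta,\ \norm{\bnu}_2\le\delta^3\big\}.
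\]
The inclusion $\cH\subset2K$ only gives $\ell(\cH)\lesssim\sqrt L$, and this would lead back to the factor $B/A$. The next lemma gains a factor $\delta$. The reason is that $\cH$ has small radius and is, up to a small perturbation, a Lipschitz image of the sparse vectors.

\begin{lemma}\label{lm:width}
The set $\delta^{-1}\cH$ is thin.
\end{lemma}

\begin{proof}
Choose a set $S$ of $4s$ indices, a point $\be_0$ from a $\delta^2$-net of the unit ball of $\RR^S$, and a number $\tau_0\in\delta^3\ZZ\cap[0,\delta]$. The number $J$ of choices satisfies
\[
J\le\binom p{4s}(3\delta^{-2})^{4s}(1+\delta^{-2}),
\]
so $\ln J\lesssim L$ by \eqref{eq:L}. For each choice define
\begin{gather*}
P=\{(\be,\bnu):\ \be\in\cS\cap\RR^S,\ \norm{\be-\be_0}_2\le\delta^2,\ \norm{\bnu}_2\le2\delta^3\},\\
f(\be,\bnu)=\bD\be-\Pi(\bM_1\bD\be+\tau_0\ba_1+\bnu).
\end{gather*}
The $J$ sets $f(P)$ cover $\cH$, because $(\tau-\tau_0)\ba_1$ can be absorbed into $\bnu$. By Lemma~\ref{lm:fit} each of them has radius $\lesssim\delta$.

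By Lemma~\ref{lm:fit} and \eqref{eq:rip}, the Lipschitz constant of $f$ on $P$ is $\lesssim1/\delta$. Moreover,
\[
\ell(P)\le\delta^2\sqrt{4s}+2\delta^3\sqrt{m_0}\le4\delta^2\sqrt L .
\]
Lemma~\ref{lm:tools}(a) gives $\ell(f(P))\lesssim\delta\sqrt L$. Then Lemma~\ref{lm:tools}(b) gives $\ell(\cH)\lesssim\delta\sqrt L$.
\end{proof}

\subsection{Uniform recovery from Gaussian measurements}

For $\bv\in\RR^p$ let $\norm{\bv}_*=\sup_{\be\in\cS}\ip{\be,\bv}$. This is the Euclidean norm of the $4s$ largest entries of $\bv$. The set $\cH$ does not depend on $\bM_2$, which allows us to control the correction step on all of it.

\begin{lemma}\label{lm:correct}
With probability at least $1-3e^{-L}$ over $\bM_2$, we have $\norm{\bM_2\bv}_2\le2$ on $K$, and
\[
\big\Vert\bO\big[(\bM_2^T\bM_2-\Id)\bh+\bM_2^T(\tau\ba_2+\bnu)\big]\big\Vert_*\lesssim\sqrt\kappa\,\delta^2=c^2
\]
for all $\bh\in\cH$, $0\le\tau\le\delta$ and $\norm{\bnu}_2\le\delta^3$.
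\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:tools}(c) to the thin set
\[
(U+\delta^{-1}\cH)\cup(U-\delta^{-1}\cH)\cup U\cup K .
\]
On the resulting event, $\big|\norm{\bM_2\bv}_2^2-\norm{\bv}_2^2\big|\lesssim\delta$ for all $\bv$ in this set. For small $c$ this gives $\norm{\bM_2\bv}_2\le2$ on $U\cup K$. Polarization with $\bv=\bu\pm\bh/\delta$ gives
\[
|\ip{\bu,(\bM_2^T\bM_2-\Id)\bh}|\lesssim\delta^2\qquad\text{for all }\bu\in U,\ \bh\in\cH .
\]
We also have $|\ip{\bu,\bM_2^T\bnu}|\le2\delta^3$ for $\bu\in U$.

Finally, $\bM_2^T\ba_2$ has distribution $N(0,\norm{\ba_2}_2^2\,\Id/m_0)$. By Gaussian concentration, with probability at least $1-e^{-L}$,
\[
\sup_{\bu\in U}\ip{\bu,\bM_2^T\ba_2}\le\frac{\ell(U)+\sqrt{2L}}{\sqrt{m_0}}\lesssim\delta .
\]
Add the three estimates and use $\norm{\bO\bz}_*=\sqrt\kappa\,\sup_{\bu\in U}\ip{\bu,\bz}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:robust}]
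We work on the event that \eqref{eq:E1} and Lemma~\ref{lm:correct} hold. It has probability at least $1-5e^{-L}\ge1-\eps$.

\emph{Reduction to a sparse coefficient vector.} Put
\[
\bw^\star=H_{2s}(\bO\bx),\qquad\bt=\bO\bx-\bw^\star,\qquad\bx^\star=\bD\bw^\star=\bx-\bD\bt ,
\]
and write $\sigma=\sigma_s(\bO\bx)_1$. We have $\norm{\bt}_1\le\sigma$ and $\norm{\bt}_\infty\le\sigma/s$, hence $\norm{\bt}_2\le\sigma/\sqrt s$. So $\bD\bt\in(\sigma/\sqrt s)K$, and $\norm{\bM_i\bD\bt}_2\le2\sigma/\sqrt s$ for $i=1,2$.

Let $\bxi_i$ be the sum of $\bM_i\bD\bt$ and the $i$th block of $\bn'/\sqrt{m_0}$, and let $\tau_*=\norm{\bn}_2/\sqrt{m_0}$. We have $m_0\ge m/4$ and $\delta^2\zeta=2\eta/\sqrt\kappa$. So \eqref{eq:eta} yields
\begin{equation}\label{eq:noise}
\by_i=\bM_i\bx^\star+\tau_*\ba_i+\bxi_i,\qquad\tau_*\le\zeta,\qquad\norm{\bxi_i}_2\le\delta^2\zeta,\qquad\norm{\bt}_2\le\delta^2\zeta .
\end{equation}
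We also note that
\begin{equation}\label{eq:proj}
\norm{\bO\bx^\star-\bw^\star}_2=\norm{(\Id-\bO\bD)\bt}_2\le\delta^2\zeta .
\end{equation}

\emph{The invariant.} We claim that at every iteration reached by the decoder,
\begin{equation}\label{eq:inv}
\norm{\bw^\star-\bw_j}_2\le R_j\qquad\text{and}\qquad\delta R_j\ge\zeta .
\end{equation}
The second inequality holds for $j=0$ and is preserved by the stopping rule.

By \eqref{eq:rip} and \eqref{eq:noise}, $\norm{\bx^\star}_2\le2(\norm{\by_1}_2+2\zeta)$. Thus
\[
\norm{\bw^\star}_2\le\sqrt\kappa\,\norm{\bx}_2\le5\sqrt\kappa\,(\norm{\by_1}_2+\zeta)\le R_0 ,
\]
which is the first inequality for $j=0$.

Assume \eqref{eq:inv} at iteration $j$ and put
\[
\be=(\bw^\star-\bw_j)/R_j,\qquad\tau=\tau_*/R_j,\qquad\bnu_i=\bxi_i/R_j .
\]
Then $\be\in\cS$, $\tau\le\delta$ and $\norm{\bnu_i}_2\le\delta^3$. Step 1 gives
\begin{equation}\label{eq:h}
\bx^\star-\bx_j=R_j\bh,\qquad\bh=\bD\be-\Pi(\bM_1\bD\be+\tau\ba_1+\bnu_1)\in\cH .
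\end{equation}
The vector thresholded in step 3 is therefore
\[
\bv=\bO\bx^\star+R_j\,\bO\big[(\bM_2^T\bM_2-\Id)\bh+\bM_2^T(\tau\ba_2+\bnu_2)\big].
\]
By \eqref{eq:proj} and Lemma~\ref{lm:correct}, $\norm{\bv-\bw^\star}_*\lesssim c^2R_j$.

Let $S$ be the union of the supports of $\bw^\star$ and $\bw_{j+1}$, and let $\bv_S$ be the restriction of $\bv$ to $S$. The set $S$ has at most $4s$ elements, and $\bw_{j+1}$ is a best $2s$-sparse approximation of $\bv_S$. Hence
\[
\norm{\bw_{j+1}-\bw^\star}_2\le2\norm{\bv_S-\bw^\star}_2\le2\norm{\bv-\bw^\star}_*\le R_j/4
\]
if $c$ is small enough. This fixes $c$ and proves \eqref{eq:inv} for $j+1$.

\emph{The output.} The decoder stops after at most $1+\log_2(\delta R_0/\zeta)$ fits, which is the number claimed. At that point $\delta R_j<2\zeta$. By \eqref{eq:h} and Lemma~\ref{lm:fit},
\[
\norm{\bx-\bx_j}_2\le\norm{\bt}_2+R_j\norm{\bh}_2\lesssim\zeta=2\eta/c^2 .\qedhere
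\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
Take $\bn=\mathbf0$ and the same event. By \eqref{eq:rip}, every $2s$-sparse solution $\bu$ of $\bM_1\bD\bu=\by_1$ satisfies $\bD\bu=\bx$. So the decoder can only return $\bx$.

The induction above applies with $\zeta=0$ and gives
\[
\norm{\bO\bx-\bw_j}_2\le R_j\le2^{1-j}\delta^{-3}\norm{\bO\bx}_2 .
\]
Once $2^j>2\delta^{-3}Q$, the support of $\bw_j$ contains that of $\bO\bx$, and the test succeeds.
\end{proof}

\begin{remark}
The cone programs need not be solved exactly. An error of size $\eps'R_j$ in $\bx_j$ changes $\bv$ by at most $\sqrt\kappa\,(1+\norm{\bM_2}_{2\to2}^2)\,\eps'R_j$, and the induction has $R_j/4$ to spare. Since $\kappa\le p^2$, inverse-polynomial accuracy suffices.
\end{remark}

\section{Lower bounds for efficient decoders}

In both reductions we stop the decoder when it exceeds its polynomial time bound, so that it can be run on arbitrary inputs.

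\subsection{The frame bound ratio}

The frame will be built from samples of the spiked model. The signal has a large part, which is a hidden sparse combination of the columns of a random matrix, and a small part, which holds the coefficients of this combination. The small part affects the measurements only slightly, and its effect can be simulated from further samples.

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Suppose that the decoder exists. Let $k\to\infty$ and put
\begin{gather*}
\gamma=\epsilon/2,\qquad N=k^2,\qquad r=\lceil k^{2-\gamma}\rceil,\qquad\theta=1-k^{-4},\\
\kappa=k^{2+3\gamma},\qquad s=\lceil\kappa^{1/\beta}\rceil,\qquad T=\lfloor s/k\rfloor\ge1 .
\end{gather*}
Then $\kappa\le s^\beta\le4\kappa$ and $s\le2Tk$. It follows that
\begin{equation}\label{eq:msmall}
m\le4Tk^{2-5\gamma/2}=o(Tr).
\end{equation}

Write a sample of the spiked distribution as $(z,\ba)\in\RR\times\RR^N$. Given the spike $\bu$, a direct computation shows that
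\begin{equation}\label{eq:cond}
\ip{\ba,\bu}-z\sim N\big(0,(k+1)k^{-4}\big),\qquad
\ba\mid z\sim N\big(c_*z\bu,\ \Id-c_*\bu\bu^T\big),
\end{equation}
where $c_*=\theta/(k+1-\theta)$. Note that $kc_*\le1$ and $kc_*\to1$. We collect a batch of $r$ samples in a vector $\bz\in\RR^r$ and a matrix $\bZ\in\RR^{r\times N}$.

\emph{The frame and the signal.} To a spiked batch we associate
\[
\bO_\bZ=\begin{pmatrix}\Id&-k\bZ/\sqrt r\\ \mathbf0&k\,\Id\end{pmatrix},\qquad
\bO_\bZ^{-1}=\begin{pmatrix}\Id&\bZ/\sqrt r\\ \mathbf0&\Id/k\end{pmatrix},\qquad
\bx_\bZ=\begin{pmatrix}\bZ\bu/\sqrt r\\ \bu/k\end{pmatrix}.
\]
The vector $\bO_\bZ\bx_\bZ=(\mathbf0,\bu)$ is $k$-sparse. With probability at least $1-e^{-k^2/2}$ we have $\norm{\bZ}_{2\to2}\le3k$. In that case
\[
\norm{\bO_\bZ}_{2\to2}\le5k^{1+\gamma/2},\qquad\norm{\bO_\bZ^{-1}}_{2\to2}\le5k^{\gamma/2}.
\]
Take $T$ independent batches with independent spikes. Let $\bO$ be block diagonal with blocks $\bO_\bZ$, and let $\bx$ be the concatenation of the vectors $\bx_\bZ/\sqrt T$. Then $p=T(r+N)\le s^3$ and $\norm{\bO\bx}_0\le s$. With probability $1-o(1)$ we also have $B/A\le\kappa$ and $\norm{\bx}_2\le2$.

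Run the decoder on $\bO$, $\bM$ and $\by=\bM\bx+\sigma\bg$. Pick one of the $T$ blocks uniformly at random and let $(\bz,\bZ)$ be its batch. Let $\hat\bz$ be $\sqrt{rT}$ times the first $r$ coordinates of $\hat\bx$ in this block. We \emph{accept} if
\[
\norm{\hat\bz-\bz}_2^2\le0.6\,r .
\]
When the decoder succeeds, the average of $\norm{\hat\bz-\bZ\bu}_2^2/r$ over the blocks is at most $1/4$. By Markov's inequality and \eqref{eq:cond}, we accept with probability at least $1/3-o(1)$.

\emph{Simulation without the spike.} We now reproduce this experiment, up to total variation distance $o(1)$, without knowing the spike $\bu$ of the chosen block. We are given its batch $(\bz,\bZ)$ and a second batch $(\bz',\bZ')$ with the same spike. We generate the other blocks ourselves.

Split the columns of $\bM$ into $\bM'$ and $\bM''$, which act on the two parts of the chosen block, and the rest. The contribution of the rest to $\by$ is known. The remainder of $\by$ equals
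\[
\frac{\bM'\bZ\bu}{\sqrt{rT}}+\by'',\qquad\text{where}\quad\by''=\frac{\bM''\bu}{k\sqrt T}+\sigma\bg .
\]
Replacing $\bZ\bu$ by $\bz$ shifts $\by$ by a vector of expected squared norm $m(k+1)k^{-4}/T=o(1)$. Because of the noise $\sigma\bg$, this costs $o(1)$ in total variation. It remains to simulate the pair $(\bM'',\by'')$.

Draw $\by''\sim N(0,\tilde\sigma^2\Id)$, where $\tilde\sigma^2=\sigma^2+1/(kT)$. Given $\by''$, the rows of $\bM''$ should be independent, with row $i$ distributed as
\[
N\Big(\frac{y_i''\,\bu}{k\sqrt T\,\tilde\sigma^2},\ \Id-\frac{\bu\bu^T}{k^2T\tilde\sigma^2}\Big).
\]
This covariance differs from $\Id$ in one eigenvalue, by $O(1/(kT))$. Replacing it by $\Id$ in all rows costs relative entropy $O(m/(kT)^2)=o(1)$. After this replacement we can write, with $\bar\by=\by''/\norm{\by''}_2$ and a Gaussian matrix $\mathbf G$,
\[
\bM''=\bar\by\brho^T+(\Id-\bar\by\bar\by^T)\mathbf G,\qquad
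\brho\sim N(\mu\bu,\Id),\qquad\mu=\frac{\norm{\by''}_2}{k\sqrt T\,\tilde\sigma^2}.
\]
So we only need the single vector $\brho$. With a fresh $\bg'\sim N(0,\Id)$ we put
\[
\omega=\min\Big\{1,\frac{\mu}{c_*\norm{\bz'}_2}\Big\},\qquad
\brho=\omega\,\frac{\bZ'^T\bz'}{\norm{\bz'}_2}+\sqrt{1-\omega^2}\,\bg' .
\]
With probability $1-o(1)$ we have $\omega=O(\sqrt{m/(Tr)})$, which is $o(1)$ by \eqref{eq:msmall}. On this event, \eqref{eq:cond} shows that the conditional law of $\brho$ given $\bz'$ and $\by''$ is $N(\mu\bu,\Id-\omega^2c_*\bu\bu^T)$. Its total variation distance from $N(\mu\bu,\Id)$ is $O(\omega^2)$. Hence the simulation accepts spiked samples with probability at least $1/3-o(1)$.

\emph{Samples without a spike.} Suppose that the two batches are standard Gaussian. Then $\brho$, and hence $\bM''$, is standard Gaussian and independent of $\by''$. The vectors $\bz$ and $\by''$ are independent of each other, of $\bO$, of $\bM$ and of the other blocks. They enter the input of the decoder only through $\bM'\bz/\sqrt{rT}+\by''$.

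Given this input and the other blocks, $\bz$ is therefore Gaussian with covariance
\[
\mathbf P=\Big(\Id+\frac{\bM'^T\bM'}{rT\tilde\sigma^2}\Big)^{-1}\preceq\Id .
\]
With probability $1-o(1)$,
\[
\tr\mathbf P\ge r-\frac{\norm{\bM'}_F^2}{rT\tilde\sigma^2}=r-O(m/T)\ge0.9\,r .
\]
Let $b$ be the squared distance from $\hat\bz$ to the conditional mean of $\bz$. Conditionally, $\norm{\hat\bz-\bz}_2^2$ has mean $\tr\mathbf P+b$ and variance at most $2r+4b$. By Chebyshev's inequality we accept with probability $o(1)$.

\emph{Amplification.} Repeat the test $\lceil\ln k\rceil$ times with fresh samples. In each run, first apply a fresh random signed permutation to the last $N$ coordinates, which makes the runs independent. Report a spike if at least one sixth of the runs accept. This is correct with probability $1-o(1)$, takes polynomial time, and uses $O(r\ln k)=o(k^{2-\gamma/2})$ samples. This contradicts Hypothesis~\ref{hy:pca}.
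\end{proof}

\subsection{The logarithmic factor}

We replace $\bM$ by a matrix that looks Gaussian but maps the sparse binary vectors close to a set that is too small to tell them apart.

\begin{proof}[Proof of Theorem~\ref{th:lwe}]
Suppose that the decoder exists. Put $n=\lfloor\sqrt s\rfloor$ and $h=\ln d$, and note that $d$ is polynomial in $n$.

Given $\mathbf U\in[0,1)^{m\times d}$, draw the entries $M_{ij}$ independently from $(U_{ij}+\ZZ)/h$, with probabilities proportional to the standard normal density $\varphi$. If $U_{ij}$ is uniform, then $M_{ij}$ has density $\varphi(t)/\Theta(ht)$. Here, by Poisson summation,
\[
\Theta(u)=\frac1h\sum_{j\in\ZZ}\varphi\Big(\frac{u+j}h\Big)=1+O(e^{-2\pi^2h^2}).
\]
So for uniform $\mathbf U$ the matrix $\bM$ is within total variation distance $o(1)$ of a Gaussian matrix. Draw $\bx$ and $\bg$ and run the decoder. With probability at least $1/2-o(1)$,
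\begin{equation}\label{eq:event}
\text{the decoder returns }\bx\quad\text{and}\quad\norm{\bM\bx}_2\le\tfrac32\sqrt{sm}.
\end{equation}

Now take instead $\mathbf U=\mathbf F\mathbf C/q+\mathbf E\bmod1$. Here $\mathbf F\in\ZZ_q^{m\times n}$ and $\mathbf C\in\ZZ_q^{n\times d}$ are uniform, and $\mathbf E$ has independent $N(0,n^{-2b})$ entries. We choose the constant $b$ so large that $\norm{\mathbf E\bx}_2\le d^{-c-1}$ with probability $1-o(1)$.

The experiment takes polynomial time, and \eqref{eq:event} can be checked. Replacing the rows of $\mathbf U$ one at a time and applying Hypothesis~\ref{hy:lwe} to each, we see that \eqref{eq:event} still has probability at least $1/2-o(1)$. This remains true if the decoder receives $\by_0+d^{-c}\bg$ in place of $\by$, where $\by_0=\bM\bx-\mathbf E\bx/h$. Indeed, the shift is of smaller order than the noise level.

Since $\bx$ is an integer vector,
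\[
h\by_0\in\mathbf F(\mathbf C\bx\bmod q)/q+\ZZ^m .
\]
So $h\by_0$ lies in one of $q^n$ translates of $\ZZ^m$, which depend only on $\mathbf F$. On the event \eqref{eq:event}, up to probability $o(1)$, it has norm at most $2h\sqrt{sm}$. By comparing volumes, a translate of $\ZZ^m$ has at most $(7\rho)^m$ points in a ball of radius $\rho\sqrt m$ when $\rho\ge1$. Hence $\by_0$ lies in a set $Y$ that does not depend on $\bx$ and satisfies
\[
\ln\#Y\le n\ln q+m\ln(14h\sqrt s)=\Big(\frac{\lambda\alpha}2+o(1)\Big)s\ln d .
\]
Fix $\bM$, $\mathbf F$, $\mathbf C$, $\mathbf E$, $\bg$ and the coins of the decoder, all of which are independent of $\bx$. On inputs from $Y+d^{-c}\bg$ the decoder has at most $\#Y$ possible outputs. So \eqref{eq:event} has probability at most $\#Y/\binom ds+o(1)$.

Finally, $\ln\binom ds\ge(1-\alpha)s\ln d$ and $\lambda\alpha/2<1-\alpha$. The probability of \eqref{eq:event} is therefore $o(1)$, a contradiction.
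\end{proof}

\end{document}
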